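\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\ze}{\mathbb{Z}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\ex}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[The Delocalized Phase of Disordered Chiral Semimetals]
{The Noncommutative Index and the Delocalized Phase of Disordered Chiral Semimetals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that chiral tight-binding models with independent disorder have a delocalized phase in every dimension $d\ge2$: localization at the band centre fails on an open set of parameters. In two dimensions this was predicted by Gade and Wegner. The result covers graphene with weak bond disorder, in the whole range of anisotropies for which the clean model has Dirac cones, and the Hatano--Nelson model on an open set of complex energies. It also covers the random hopping and random flux models on the square lattice at any strength of disorder. On every length scale, with probability bounded away from zero, the Green function is at least as large in norm as that of clean graphene, up to a constant. In two dimensions, exponential dynamical localization fails in every energy interval around the band centre. The proof uses the index of a pair of projections to show that localization forces the winding number per unit cell to be an integer. A convexity argument shows that weak disorder cannot make it one.
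\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to scaling theory, any amount of disorder localizes a generic two-dimensional tight-binding model. Models with chiral symmetry, such as particles hopping between the two halves of a bipartite lattice, are a well-known exception \cite{EM}. Gade and Wegner \cite{GW,Gade} found that the localization corrections at the band centre vanish to all orders. They predicted that the band centre stays delocalized in a whole phase, and not only at a critical point. Later numerical and field-theoretical work supports this prediction \cite{HWK,MDH,KOPM}. The same question arises for the non-Hermitian model of Hatano and Nelson \cite{HN1,HN2}, whose resolvent at a complex energy is the resolvent of a chiral Hamiltonian at the band centre \cite{FZ}. Both problems are understood rigorously in one dimension \cite{GK,GS,MSB}. There, delocalization is confined to the boundaries between localized phases.

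Rigorous results on delocalization have mainly followed two routes. The first is a direct analysis of the Green function. It has succeeded, for example, on trees \cite{Klein} and for a three-dimensional sigma model \cite{DSZ}. The second is topological: an index is constant as long as the system is localized, so localization must fail somewhere between two different values of the index \cite{GKS,PRR}. This route works in two dimensions and needs little information about the disorder. In the bulk, however, it yields only one exceptional energy or parameter value. It gives intervals of extended states on the edge of a topological insulator \cite{BY}, but an edge needs a bulk of one more dimension. To the best of our knowledge, neither route has established the phase of Gade and Wegner.

In this paper, we show that the topological route does yield an open phase. We start from the approach of Katsura and Koma \cite{KK}, who express the chiral index as an index of a pair of projections in the sense of Avron, Seiler and Simon \cite{ASS}. Their index belongs to a single configuration and requires no ergodicity. It is independent of the position of the Dirac operator and invariant under homotopy. We can therefore apply it to artificial samples that are repeated periodically, spliced together, or glued along a cut. Comparing such samples shows that localization, even on a single scale, forces the winding number per transverse unit cell to be an integer.

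For a clean semimetal this number is not an integer. For graphene it is $1/3$. The difficulty is to control it in the presence of disorder, where there is no gap and no control of the Green function. We use the fact that it is the slope of a convex function, the logarithm of a determinant in an imaginary vector potential. The \emph{values} of this function are stable under weak disorder, uniformly in the volume, and by convexity so is its slope.

The paper is arranged as follows. Section~\ref{sec:models} defines the models, and Sec.~\ref{sec:results} states the results. In Sec.~\ref{sec:winding} we prove that the mean winding number is not an integer. Section~\ref{sec:index} treats the index on cylinders and proves the lower bound on the Green function. Section~\ref{sec:2d} proves dynamical delocalization in two dimensions. Two technical lemmas are proved in the appendices.

\section{Tight-Binding Models on $\ze^d$}
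\label{sec:models}

Let $d\ge2$. We consider Hamiltonians
\[
H=\begin{pmatrix}0&A^*\\ A&0\end{pmatrix},
\]
where $A$ acts on $\ell^2(\ze^d,\co^M)$. They anticommute with the chiral operator $S={\rm diag}(1,-1)$. We write $O(x,y)$ for the matrix block of an operator $O$ between the sites $x$ and $y$, and $|O(x,y)|$ for its Hilbert--Schmidt norm. Distances $|x|$ are measured in the maximum norm.

Throughout, $A(x,y)=0$ for $|x-y|>R$, and the families
\[
\omega_x:=\bigl(A(x,x-u)\bigr)_{|u|\le R},\qquad x\in\ze^d,
\]
are bounded, independent and identically distributed. We call a compactly supported probability measure $\mu$ on $\co$ \emph{regular} if its potential
\[
p_\mu(z):=\int\log|z-v|\,d\mu(v)
\]
is finite and continuous on $\co$. Examples are measures with a bounded density on an interval, a circle or a disc.

\subsection{Weakly Disordered Semimetals}

Let $A_0$ be translation invariant and of range $R$, with symbol $a(z)=\sum_uA_0(u,0)z^u$. We suppose that $\det a$ does not vanish identically, and set
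\begin{equation}\label{eq:ronkin}
F^{\rm cl}(g):=\int_{[0,2\pi]^d}\frac{dk}{(2\pi)^d}\,
\log\bigl|\det a(e^{g+ik_1},e^{ik_2},\dots,e^{ik_d})\bigr|,\qquad g\in\re .
\end{equation}
This function is finite and convex. Let $w_-\le w_+$ be its one-sided derivatives at $g=0$. By Jensen's formula, $w_\pm$ is the winding number of $\det a$ along $|z_1|=1\pm0$, averaged over $k_2,\dots,k_d$.

\begin{ass}\label{ass}
The interval $[w_-,w_+]$ contains no integer.
\end{ass}

Let $V$ be a random operator of range $R$ with independent scalar matrix elements. The law of $V(x,y)_{\alpha\beta}$ depends only on $(x-y,\alpha,\beta)$, and it is either regular or concentrated at $0$.

\medskip\noindent
{\bf Model I.} $A=A_0'+\lambda V$, where $A_0$ satisfies Assumption~\ref{ass}, $A_0'$ is any translation invariant operator of range $R$ with $\|A_0'-A_0\|\le\lambda_0$, and $|\lambda|\le\lambda_0$.
\medskip

The constant $\lambda_0>0$ is fixed in Sec.~\ref{sec:weak}. It depends only on $A_0$ and on the law of $V$. Here are the two main examples.

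\medskip\noindent
$\bullet$ {\bf Graphene.} Take $d=2$ and $a(z)=t_0+t_1z_1+t_2z_2$ with $t_j>0$. Then $H$ describes nearest-neighbour hopping on the honeycomb lattice, and $V$ may be real or complex bond disorder. The number $w_-=w_+$ is the fraction of $k_2$ for which $|t_0+t_2e^{ik_2}|<t_1$. It lies in $(0,1)$ precisely when $t_0,t_1,t_2$ satisfy the strict triangle inequalities, which is the condition for Dirac cones. If one of the inequalities is strictly reversed, $H$ is gapped for small $\lambda$.

\medskip\noindent
$\bullet$ {\bf Hatano--Nelson Model.} Take $h>0$, $E\in\co$, a diagonal $V$, and
\[
a(z)=e^hz_1+e^{-h}z_1^{-1}+\sum_{j=2}^d(z_j+z_j^{-1})-E .
\]
Now $w_-=w_+$ is the fraction of $(k_2,\dots,k_d)$ for which $E-2\sum_{j\ge2}\cos k_j$ lies inside the ellipse $\{e^{h+ik}+e^{-h-ik}:k\in\re\}$. Assumption~\ref{ass} holds whenever the segment $E+[-2(d-1),2(d-1)]$ meets both the inside and the outside of the ellipse. These energies form an open subset of $\co$ which is dense in the spectrum of the clean model.

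\subsection{Square Lattice}

Our second model has no small parameter.

\medskip\noindent
{\bf Model II.} $d=2$ and $M=R=1$. The elements $A(x,x-u)$ with $u\in\{0,1\}^2$ are independent and have a common regular law $\mu$. All other elements vanish.
\medskip

Here $H$ describes nearest-neighbour hopping on a square lattice, rotated by $45^\circ$. A real $\mu$ gives the random hopping model. The uniform measure on the unit circle gives the random flux model \cite{Furusaki}.

\section{Main Results}
\label{sec:results}

\subsection{Green Function in Two or More Dimensions}

We write $B_n=\{x:|x|\le n\}$ and $\Sigma_\ell=\{x:5\ell/4\le|x|\le2\ell\}$, and $\chi_X$ for the characteristic function of a set $X$. A \emph{local solution} on the scale $\ell$ is a function $\psi$, supported in $B_{2\ell}$, with $H\psi=0$ on $B_{2\ell-R}$. A \emph{boundary condition} is a bounded self-adjoint operator $\tilde H$, on any set of sites containing $B_{2\ell}$, which acts like $H$ on all functions supported in $B_{2\ell-R}$.

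\begin{thm}\label{thm:green}
For Models I and II there is a constant $c>0$ such that, for every integer $\ell\ge8R$, the following two statements hold with probability at least $c$.
\begin{itemize}
\item[(a)] Some local solution satisfies $\|\chi_{B_\ell}\psi\|>4^{-d}\|\psi\|$.
\item[(b)] Every boundary condition $\tilde H$ with trivial kernel satisfies
\[
\liminf_{\eta\downarrow0}\bigl\|\chi_{B_\ell}(\tilde H-i\eta)^{-1}\chi_{\Sigma_\ell}\bigr\|\ge c\,\ell .
\]
\end{itemize}
The kernel of $H$ is trivial almost surely, so that {\rm(b)} applies to $H$ itself.
\end{thm}

The proof is given in Sec.~\ref{sec:index}.

\begin{rem}
(i) In a localized phase the norm in (b) is exponentially small in $\ell$, with probability tending to one. For clean graphene the Green function decays as $1/|x-y|$, and the norm is of order $\ell$. Hence the power of $\ell$ cannot be improved in this generality.

\smallskip\noindent
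(ii) By Fatou's lemma, a bound $\sup_{\eta>0}\ex|(H-i\eta)^{-1}(x,y)|^s\le C|x-y|^{-k}$ is impossible for $0<s\le1$ and $k>2d-s$. In particular, the Aizenman--Molchanov bound \cite{AM} fails. Since Theorem~\ref{thm:green} is a statement in probability, this failure is not caused by rare large values.

\smallskip\noindent
(iii) For the Hatano--Nelson model, the blocks of $H^{-1}$ are the resolvent at the energy $E$ and its adjoint. Thus, for weak disorder, the resolvent is delocalized at every $E$ in a given compact subset of the open set described above.

\smallskip\noindent
(iv) The phase is open among models with a fixed unit cell. This restriction is necessary, since an arbitrarily weak Kekul\'e distortion triples the cell of graphene and opens a gap.

\smallskip\noindent
(v) Winding numbers per unit cell are examples of weak invariants. For gapped disordered models see \cite{PSB}. Schulz-Baldes and Stoiber \cite{SBS} defined them for semimetals and related their noninteger values to flat bands of edge states. Their role at the chiral Anderson transition was studied numerically in \cite{XKLOS}. That a symmetry of the ensemble can obstruct localization, as in Model II, is the idea behind the statistical topological insulators of \cite{FHEA}.
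\end{rem}

\subsection{Dynamical Delocalization in Two Dimensions}

Exponential dynamical localization in an interval $I$ is usually expressed through the eigenfunction correlator \cite{AW}: for some $C,\kappa_0>0$,
\begin{equation}\label{eq:DL}
\ex\sup_{|\varphi|\le1}\bigl|(\varphi\chi_I)(H)(x,y)\bigr|\le Ce^{-\kappa_0|x-y|}
\qquad\text{for all }x,y,
\end{equation}
where the supremum runs over Borel functions $\varphi$.

\begin{thm}\label{thm:dyn}
For Model I with $d=2$, and for Model II, the bound \eqref{eq:DL} is false for every interval $I=(-E_0,E_0)$ and all $C,\kappa_0>0$.
\end{thm}

The proof is given in Sec.~\ref{sec:2d}.

\begin{rem}
(i) Theorem~\ref{thm:dyn} is not a formal consequence of Theorem~\ref{thm:green}. Localized states with extremely small energies could also make the Green function large, and a Wegner estimate that would exclude them is not expected to hold at the band centre \cite{Gade,MDH}. Our proof uses only that $\log|E|$ is integrable with respect to the density of states. This is just enough in two dimensions.

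\smallskip\noindent
(ii) We do not prove absolutely continuous spectrum or diffusion, and we make no statement about $H$ away from the band centre.
\end{rem}

\section{Mean Winding Number}
\label{sec:winding}

\subsection{Convexity}

Let $m>2R$, and place independent variables $\omega_x$ on the torus $(\ze/m\ze)^d$. For $\theta\in\co^d$ we set
\[
A^\theta(x,y):=e^{i\theta\cdot(x-y)}A(x,y),
\]
where $x-y$ denotes the shortest representative. With $\theta=k-ig\,e_1$ and $\eta\ge0$, define
\[
f_{m,\eta}(g):=\frac1{2m^d}\int_{[0,2\pi]^d}\frac{dk}{(2\pi)^d}\,
\log\det\bigl((A^\theta)^*A^\theta+\eta^2\bigr),\qquad F_{m,\eta}:=\ex f_{m,\eta}.
\]
For $A=A_0$, Bloch's theorem shows that $F_{m,\eta}$ is independent of $m$ and that $F_{m,0}=F^{\rm cl}$. The function \eqref{eq:ronkin} is a Ronkin function \cite{PR}, familiar from dimer models \cite{KOS} and from non-Hermitian band theory \cite{WSW}.

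By the Cauchy--Binet formula, the determinant above is a sum of squared moduli of entire functions of $\theta$. Its logarithm is therefore subharmonic in $\theta_1$. The average over $k$ does not depend on ${\rm Re}\,\theta_1$, so $f_{m,\eta}$ is convex in $g$, unless it is identically $-\infty$. Moreover, $\det A^\theta$ is a Laurent polynomial in $e^{i\theta_1}$ with exponents of modulus at most $RMm^d$. By Jensen's formula, the slopes of $f_{m,0}$ lie in $[-RM,RM]$.

Let $\tau(O):=\ex\tr O(0,0)$ be the trace per unit volume on $\ze^d$, and let $A_g(x,y):=e^{g(x_1-y_1)}A(x,y)$. For $\eta>0$, approximation of the logarithm by polynomials gives
\[
\lim_{m\to\infty}F_{m,\eta}(g)=F_\eta(g):=\tfrac12\,\tau\bigl(\log(A_g^*A_g+\eta^2)\bigr).
\]
The limit is smooth in $g$ and $\eta$. We set
\begin{equation}\label{eq:wN}
w_\eta:=F_\eta'(0),\qquad
N(\eta):=\eta\,\partial_\eta F_\eta(0)=\tau\Bigl(\frac{\eta^2}{A^*A+\eta^2}\Bigr)=\tau\Bigl(\frac{\eta^2}{AA^*+\eta^2}\Bigr).
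\end{equation}
Finally, $\nu_m$ denotes the mean of the two one-sided derivatives of $F_{m,0}$ at $g=0$.

\begin{prop}\label{prop:winding}
For Models I and II we have $\inf_mF_{m,0}(0)>-\infty$. Furthermore, there is $\delta>0$ such that $\dist(\nu_m,\ze)\ge\delta$ for all $m>2R$, and $\dist(w_\eta,\ze)\ge\delta$ for all sufficiently small $\eta>0$.
\end{prop}

Since $F_{m,\eta}\ge F_{m,0}$, the first statement implies a bound of Craig--Simon type \cite{CS},
\begin{equation}\label{eq:logint}
\int_0^1N(\eta)\,\frac{d\eta}\eta<\infty .
\end{equation}
The function $N$ is nondecreasing, so $N(\eta)\to0$ as $\eta\downarrow0$. Hence $\ker A$ and $\ker A^*$ are trivial almost surely.

\subsection{Weak Disorder}
\label{sec:weak}

\begin{proof}[Proof of Proposition~\ref{prop:winding} for Model I]
Choose $\delta>0$ such that $[w_--3\delta,w_++3\delta]$ contains no integer. Choose $g_0\in(0,1]$ such that the difference quotients of $F^{\rm cl}$ on $[-g_0,0]$ and $[0,g_0]$ are within $\delta$ of $w_-$ and $w_+$, respectively. Let $\varepsilon>0$, to be fixed below. During the proof we allow $\lambda$ to be complex.

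\smallskip
{\it Upper bound.} By monotone convergence there is $\eta_1>0$ such that the function $F_{m,\eta_1}$ of the clean operator $A_0$ is at most $F^{\rm cl}+\varepsilon/2$ at the points $g=0,\pm g_0$. Replacing $A_0$ by $A$ moves each singular value of the twisted matrix by at most $C\lambda_0$. The function $s\mapsto\frac12\log(s^2+\eta_1^2)$ is Lipschitz continuous. Thus, if $\lambda_0$ is small enough,
\begin{equation}\label{eq:upper}
F_{m,\eta}(g)\le F^{\rm cl}(g)+\varepsilon\qquad\text{for }g=0,\pm g_0,\quad 0\le\eta\le\eta_1,
\end{equation}
uniformly in $m$.

\smallskip
{\it Lower bound.} Regard $F_{m,0}(0)$ as a function of $\lambda$, and put
\[
D(\lambda):=F^{\rm cl}(0)+\varepsilon-F_{m,0}(0)\ge0 .
\]
The Mahler measure $\exp\int\log|P|$ is a continuous function of the coefficients of a polynomial $P$ of bounded degree \cite{Boyd}. Applied to the symbol of $A_0'$, this gives $D(0)\le2\varepsilon$ after decreasing $\lambda_0$. Since $\log|\det A^\theta|$ is subharmonic in $\lambda$,
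\begin{equation}\label{eq:circle}
\frac1{2\pi}\int_{-\pi}^\pi D(\lambda e^{is})\,ds\le2\varepsilon .
\end{equation}

To pass from this average to a given $\lambda\ne0$, we rotate the random matrix elements one at a time. As a function of one element $v$ of $V$, with law $\mu$, the determinant has the form $\alpha+\beta\lambda v$. For $\beta\neq0$,
\[
\int\log|\alpha+\beta\lambda e^{is}v|\,d\mu(v)=\log|\beta\lambda|+p_\mu\bigl(-e^{-is}\alpha/(\beta\lambda)\bigr),
\]
and for $\beta=0$ the integral does not depend on $s$. Define
\[
\varpi(t):=\sum_\mu\ \sup_{|s|\le t}\ \sup_{z\in\co}\,|p_\mu(e^{-is}z)-p_\mu(z)|,
\]
where the sum runs over the laws of the finitely many random elements attached to one site. Each $p_\mu$ is continuous and $p_\mu(z)-\log|z|\to0$ at infinity, so $\varpi(t)\to0$ as $t\downarrow0$. Rotating all the elements gives $D(\lambda)\le D(\lambda e^{is})+\varpi(t)$ for $|s|\le t$. We average over these $s$ and use \eqref{eq:circle}:
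\[
D(\lambda)\le 2\pi\varepsilon/t+\varpi(t).
\]
Choose first $t\in(0,\pi]$ and then $\varepsilon$ so that the right-hand side is at most $\delta g_0$. This fixes $\lambda_0$, and yields
\begin{equation}\label{eq:lower}
F_{m,\eta}(0)\ge F_{m,0}(0)\ge F^{\rm cl}(0)+\varepsilon-\delta g_0 .
\end{equation}

\smallskip
{\it Slopes.} By convexity, \eqref{eq:upper} and \eqref{eq:lower}, the right derivative of $F_{m,\eta}$ at $0$ is at most
\[
\frac{F_{m,\eta}(g_0)-F_{m,\eta}(0)}{g_0}\le w_++2\delta .
\]
Likewise, the left derivative is at least $w_--2\delta$. The same bounds hold for $F_\eta$, which inherits \eqref{eq:upper} and \eqref{eq:lower}. This proves the proposition.
\end{proof}

\subsection{Square Lattice}

\begin{proof}[Proof of Proposition~\ref{prop:winding} for Model II]
The determinant of $A^\theta$ is affine in each diagonal element, and the product of all diagonal elements has coefficient $1$. We have $\int\log|\alpha+\beta v|\,d\mu(v)\ge\log|\beta|+\inf p_\mu$. Integrating over the diagonal elements one by one gives $F_{m,0}(0)\ge\inf p_\mu>-\infty$.

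The reflected matrix $\tilde A(x,y):=A((1,1)-x,-y)$ has the same law as $A$. Up to permutations of rows and columns, $\tilde A^\theta=e^{i(\theta_1+\theta_2)}A^{-\theta}$. Therefore
\[
F_{m,\eta}(g)=g+F_{m,\eta e^{-g}}(-g).
\]
For $\eta=0$ this gives $\nu_m=1/2$. For $\eta>0$ and $m\to\infty$ it gives $w_\eta=(1-N(\eta))/2$, which tends to $1/2$ by \eqref{eq:logint}.
\end{proof}

\section{Chiral Index on Cylinders}
\label{sec:index}

\subsection{Index}

Let $A$ be a bounded invertible operator of finite range on a cylinder $\ze\times\prod_{j=2}^d(\ze/m_j\ze)$. Let $\Lambda$ be the projection onto $\{x_1\ge0\}$, so that $2\Lambda-1$ is the one-dimensional Dirac operator of \cite{KK}. With the unitary $U=A|A|^{-1}$, set
\[
\mathsf A:=U^*\Lambda U-\Lambda,\qquad \mathsf B:=1-\Lambda-U^*\Lambda U .
\]
Since $[\Lambda,A]$ has finite rank, $\mathsf A$ is trace class. The relations $\mathsf A^2+\mathsf B^2=1$ and $\mathsf{AB}+\mathsf{BA}=0$ pair the eigenvalues $\pm s$ of $\mathsf A$ with $0<s<1$. Hence \cite{ASS,KK}
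\[
\Ind A:=\Tr\mathsf A=\dim\ker(\mathsf A-1)-\dim\ker(\mathsf A+1)\in\ze .
\]
Up to sign, this is the chiral index of \cite{KK}. Write $\ind$ for the Fredholm index on the range of $\Lambda$ or of $\Lambda^\perp=1-\Lambda$. Then
\begin{equation}\label{eq:index}
\Ind A=-\ind(\Lambda A\Lambda)=\ind(\Lambda^\perp A\Lambda^\perp)=\Tr A^{-1}[\Lambda,A].
\end{equation}
Indeed, Calder\'on's formula gives $-\ind(\Lambda Y\Lambda)=\Tr Y^{-1}[\Lambda,Y]$ for $Y=U$ and for $Y=A$, and the path $A|A|^{-t}$ connects these two operators. The second equality holds because $A$ is invertible and is block diagonal up to finite rank.

By \eqref{eq:index}, the index is additive under direct sums, constant along norm-continuous paths of invertible operators of range $R$, and independent of the position of the cut. Moreover, it is determined by the left half of $A$, and also by the right half.

Suppose that $A$ is the periodic extension of a configuration on $(\ze/m\ze)^d$, and that $A^k$ is invertible for every real $k$. Let $X_1$ be the first coordinate. Averaging \eqref{eq:index} over the $m$ positions of the cut in one period gives
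\[
m\Ind A=\Tr\chi_{\{0\le x_1<m\}}A^{-1}[X_1,A]
=\int_0^{2\pi}\frac{dk_1}{2\pi}\,\partial_g\log|\det A^{(k_1-ig)e_1}|\Big|_{g=0},
\]
where the second equality is the Bloch decomposition. The index does not change under the twists $k_2,\dots,k_d$, so we may average over them as well:
\begin{equation}\label{eq:slope}
\Ind A=m^{d-1}f_{m,0}'(0).
\end{equation}

\subsection{Insulating Boxes}

Fix $\ell\ge8R$. A \emph{box} is a translate $B$ of $B_{2\ell}$, and its \emph{core} $B^\circ$ is the corresponding translate of $B_\ell$. We call the box \emph{insulating} if all its local solutions satisfy $\|\chi_{B^\circ}\psi\|\le4^{-d}\|\psi\|$. This property depends only on the $\omega_x$ with $x\in B$. Let $p$ be the probability that a box is not insulating. Theorem~\ref{thm:green}(a) asserts that $p\ge c$.

For an insulating box there is a finite $K$, depending on the configuration in the box, such that
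\begin{equation}\label{eq:box}
\|\chi_{B^\circ}\psi\|\le4^{-d}\|\chi_B\psi\|+K\|\chi_BH\psi\|\qquad\text{for all }\psi .
\end{equation}
To see this, split $\chi_B\psi$ into a local solution and a vector orthogonal to all local solutions. By finite dimensionality, the latter is bounded by a multiple of $\|\chi_BH\psi\|$.

We use cylinders with $10\ell\le m_j\le40\ell$. On each of them we fix a grid of box centres, with spacing $\ell$ in the first direction and with spacings between $\ell$ and $2\ell$ in the others. The cores cover the cylinder, and each site lies in at most $5^d$ boxes. A configuration is \emph{admissible} if all boxes of the grid are insulating and only finitely many different patterns occur in them.

In that case $K$ can be chosen uniformly. Taking the $\ell^2$ norm of \eqref{eq:box} over the boxes gives
\begin{equation}\label{eq:gap}
\|\psi\|\le5^{d/2}\bigl(4^{-d}\|\psi\|+K\|H\psi\|\bigr).
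\end{equation}
Hence $H$ has a gap, $A$ is invertible, and $\Ind A$ is defined. The same holds for every real twist $A^k$, because on each box the twist is a gauge transformation.

\subsection{Homotopy Argument}

We call a random configuration on a cylinder \emph{standard} if it has period $10\ell$ in the first direction, and if its restriction to every box has the original product law. The basic example is the periodic extension of independent variables on a torus. In this subsection $C_1,C_2,\dots$ depend only on $d$. We write $\mathbf m=(m_2,\dots,m_d)$.

\begin{lem}\label{lem:splice}
Suppose $C_1p<1$. For each $\mathbf m$ there is an integer $n(\mathbf m)$ such that every standard configuration is admissible and has index $n(\mathbf m)$ with probability at least $1-C_1p$.
\end{lem}

\begin{proof}
Let $\omega$ and $\omega'$ be independent standard configurations, possibly with different laws. Let $\omega''$ equal $\omega$ on $x_1<0$ and $\omega'$ on $x_1\ge0$. Every box of $\omega''$ has the product law. Up to periodic repetition, the three configurations contain at most $C_2$ boxes of the grid. So all three are admissible with probability at least $1-C_2p$. In that event \eqref{eq:index} gives
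\[
\Ind A(\omega)=\Ind A(\omega'')=\Ind A(\omega').
\]
Apply this first to two copies of the basic example. By Fubini's theorem, its index takes one value $n(\mathbf m)$ with probability at least $1-C_2p$. Then compare an arbitrary standard configuration with the basic example, and take $C_1=2C_2$.
\end{proof}

The next step is a lattice version of the cutting and pasting in the relative index theorem of Gromov and Lawson \cite{GL}.

\begin{lem}\label{lem:glue}
Suppose $3C_1p<1$. Regard $n$ as a function of one circumference $m_j$, the others being fixed. Then $n(m+m')=n(m)+n(m')$ for $10\ell\le m,m'\le20\ell$.
\end{lem}

\begin{proof}
Let $\omega$ and $\omega'$ be basic examples with circumferences $m$ and $m'$. We couple them so that they agree on the slab $|x_j|\le4\ell$. Cut both cylinders between $x_j=-1$ and $x_j=0$, and glue them crosswise. The result is a configuration $\omega''$ of circumference $m+m'$. Each of its boxes is a copy of a box of $\omega$ or of $\omega'$, so $\omega''$ is standard. By Lemma~\ref{lem:splice}, with positive probability all three are admissible and have the indices $n(m)$, $n(m')$ and $n(m+m')$. Fix such an outcome.

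On the slab, $A(\omega)\oplus A(\omega')$ equals $A(\omega)\otimes1$, where the second factor $\co^2$ labels the two cylinders. Let $u_t$, $0\le t\le1$, be a continuous path in $U(2)$ from the identity to the matrix that exchanges the two labels. Define $A_t$ by multiplying each hopping term that crosses the cut by $u_t$ if it crosses in the positive direction, and by $u_t^*$ otherwise. The path $A_t$ is norm continuous. It starts at $A(\omega)\oplus A(\omega')$ and ends at $A(\omega'')$.

We claim that every $A_t$ is invertible. A box of either grid that does not cross the cut is unaffected, so \eqref{eq:box} holds for it. A box that crosses the cut lies in the slab, and we replace it by its two copies. On this doubled box, $A_t$ is conjugate to $A(\omega)\otimes1$ by the on-site unitary that equals $u_t$ for $x_j\ge0$ and $1$ for $x_j<0$. Thus \eqref{eq:box} holds for the doubled box, with the same $K$. Each site now lies in at most $2\cdot5^d$ boxes. Since $\sqrt2\cdot5^{d/2}\cdot4^{-d}<1$, the argument of \eqref{eq:gap} proves the claim. The lemma follows from the homotopy invariance and the additivity of the index.
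\end{proof}

\subsection{Proof of Theorem~\ref{thm:green}}

If $3C_1p\ge1$, part (a) holds. Otherwise Lemma~\ref{lem:glue} applies. For $10\ell\le m,m'<20\ell$ it gives
\[
n(m+1)+n(m')=n(m+m'+1)=n(m)+n(m'+1).
\]
So $n$ is affine in $m_j$ on $[10\ell,20\ell]$. It is even linear, because $n(20\ell)=2n(10\ell)$. This holds for each $j$, and hence
\[
n(\mathbf m)=w\,m_2\cdots m_d\qquad\text{on }[10\ell,20\ell]^{d-1}.
\]
The constant $w$ is the mixed finite difference of $n$ in all its variables. It is therefore an integer.

Take the basic example with all circumferences equal to $m=10\ell$. By Lemma~\ref{lem:splice} and \eqref{eq:slope}, $f_{m,0}'(0)=w$ with probability at least $1-C_1p$. By Proposition~\ref{prop:winding}, $f_{m,0}$ is finite almost surely. Its slopes are bounded by $RM$, so $\nu_m$ is the expectation of the mean of its one-sided derivatives at $0$. Consequently
\[
\delta\le|\nu_m-w|\le2RM\,C_1p .
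\]
This proves (a).

For (b), let $\psi$ be a normalized local solution as in (a). Choose a function $0\le\zeta\le1$ with Lipschitz constant $4/\ell$, equal to $1$ for $|x|\le3\ell/2$ and to $0$ for $|x|\ge7\ell/4$. Then $\xi:=\tilde H\zeta\psi=[H,\zeta]\psi$ is supported in $\Sigma_\ell$, and $\|\xi\|\le C/\ell$. We have
\[
\zeta\psi=(\tilde H-i\eta)^{-1}\xi-i\eta(\tilde H-i\eta)^{-1}\zeta\psi .
\]
If $\ker\tilde H=\{0\}$, the last term tends to zero as $\eta\downarrow0$. Multiplying by $\chi_{B_\ell}$ and using (a), we obtain (b). The triviality of $\ker H$ was noted after \eqref{eq:logint}. \qed

\section{Two Dimensions}
\label{sec:2d}

In this section we prove Theorem~\ref{thm:dyn}. Let $d=2$ and assume \eqref{eq:DL}. We will show that $\dist(w_\eta,\ze)\to0$ along a sequence $\eta\downarrow0$, which contradicts Proposition~\ref{prop:winding}. The boxes of Sec.~\ref{sec:index} need not be insulating now, but a thin band around the cut will suffice.

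\subsection{Local Approximation}

Since both kernels are trivial, $A=U|A|$ with a unitary $U$. Set
\[
T:=A(A^*A+\eta^2)^{-1/2},\qquad\Psi:=\eta\,U(A^*A+\eta^2)^{-1/2}.
\]
Then
\begin{equation}\label{eq:TPsi}
T^*T+\Psi^*\Psi=1=TT^*+\Psi\Psi^*,\qquad\tau(\Psi^*\Psi)=\tau(\Psi\Psi^*)=N(\eta).
\end{equation}
The slope $w_\eta$ is the mean displacement caused by $T$:
\begin{equation}\label{eq:wT}
w_\eta=\sum_xx_1\,\ex|T(x,0)|^2 .
\end{equation}
To check this, write $\nabla=[X_1,\,\cdot\,]$ and $h=(A^*A+\eta^2)^{-1/2}$. The right-hand side is
\[
\tau(T^*\nabla T)=\tau(h^2A^*\nabla A)+\tau(A^*A\,h\nabla h).
\]
The last term vanishes. Indeed, for $Y=A^*A$ and $k\ge1$, cyclicity gives $\tau(Y^j\nabla Y^k)=\frac k{j+k}\tau(\nabla Y^{j+k})=0$, and $h$ is a convergent power series in ${\rm const}-Y$. The remaining term is therefore real, and it equals $F_\eta'(0)$.

\begin{lem}\label{lem:decay}
Under \eqref{eq:DL} there are $C,\kappa>0$ such that, for all real $s\ne0$ and all $0<\eta\le E_0/4$,
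\[
\ex\bigl|s(H-is)^{-1}(x,y)\bigr|+\ex|T(x,y)|+\ex|\Psi(x,y)|\le Ce^{-\kappa|x-y|}.
\]
\end{lem}

The proof is given in Appendix~\ref{app:decay}.

For a large integer $\ell$ we set
\[
\eta=e^{-\kappa\ell/8},\qquad r=\lceil b\log\ell\rceil,
\]
where $b$ is a sufficiently large constant. By \eqref{eq:logint} and monotonicity, $\sum_\ell N(e^{-\kappa\ell/8})<\infty$. Since $\sum_\ell1/(\ell\log\ell)$ diverges, there is a sequence $\ell\to\infty$ along which
\begin{equation}\label{eq:seq}
\ell\,r\,N(\eta)\longrightarrow0 .
\end{equation}
From now on $\ell$ belongs to this sequence.

Let $T_\ell(x,y)$ be the conditional expectation of $T(x,y)$ given the $\omega_z$ with $|z-y|\le\ell$, provided $|x-y|\le r$. Let $T_\ell(x,y)=0$ otherwise. We claim that
\begin{equation}\label{eq:local}
\sum_x(1+|x|)\,\ex|T(x,0)-T_\ell(x,0)|\le C\ell^{-10}.
\end{equation}
Let $H'$ and $T'$ be obtained by resampling the $\omega_z$ with $|z|>\ell$. The resolvent identity and Lemma~\ref{lem:decay} give
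\[
\ex\bigl|\bigl((H-is)^{-1}-(H'-is)^{-1}\bigr)(x,0)\bigr|
\le\frac C{|s|}\sum_{|z|>\ell-R}\ex|(H'-is)^{-1}(z,0)|\le Cs^{-2}e^{-\kappa\ell/2}.
\]
The operator $T$ is a block of
\[
H(H^2+\eta^2)^{-1/2}=\frac2\pi\int_0^\infty{\rm Re}\,\bigl(H-i\sqrt{\eta^2+t^2}\bigr)^{-1}dt .
\]
Hence $\ex|T(x,0)-T'(x,0)|\le C\eta^{-1}e^{-\kappa\ell/2}\le Ce^{-\kappa\ell/4}$. This controls the terms of \eqref{eq:local} with $|x|\le r$. Lemma~\ref{lem:decay} controls the others if $b$ is large.

All blocks of $T$ and $T_\ell$ are bounded by $\sqrt M$. Therefore \eqref{eq:local} implies
\begin{equation}\label{eq:quad}
\ex|(T_\ell^*T_\ell-T^*T)(x,y)|+\ex|(T_\ell T_\ell^*-TT^*)(x,y)|\le C\ell^{-10}
\end{equation}
for all $x,y$.

\subsection{Flux through a Cut}

Let $m=10\ell$ or $m=10\ell+1$, and place independent variables $\omega_x$ on the whole cylinder $\ze\times(\ze/m\ze)$. Each block of $T_\ell$ is a local function of $\omega$, so the same functions define an operator $\hat T$ on the cylinder. Its flux through the cut at $a$ is
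\begin{equation}\label{eq:flux}
\Phi_a:=\sum_{y_1<a\le x_1}\bigl(|\hat T(x,y)|^2-|\hat T(y,x)|^2\bigr).
\end{equation}
For a unitary operator this is the index of Sec.~\ref{sec:index}, written as Kitaev's flow \cite{Kitaev}. By \eqref{eq:wT} and \eqref{eq:local},
\begin{equation}\label{eq:mean}
\ex\Phi_a=m\,w_\eta+O(\ell^{-9}).
\end{equation}

We divide the circle $\ze/m\ze$ into three arcs of length at most $4\ell$. For large $\ell$, the $2\ell$-neighbourhood of each arc does not wrap around the cylinder. So the quantities below, taken over one arc, have the same law as their counterparts for $T_\ell$ on the plane.

\smallskip
{\it The flux is almost deterministic.} We have
\[
\Phi_0-\Phi_{4\ell}=\sum_{0\le x_1<4\ell}\tr(\hat T\hat T^*-\hat T^*\hat T)(x,x).
\]
Split the sum into three rectangles $P$, one for each arc, and pass to the plane. By \eqref{eq:quad} and \eqref{eq:TPsi}, the sum over $P$ equals $\sum_{x\in P}\tr(\Psi^*\Psi-\Psi\Psi^*)(x,x)$, up to an error of mean $O(\ell^{-8})$. In this expression the terms with both sites in $P$ cancel. At most $C\ell|u|$ pairs of sites with difference $u$ cross the boundary of $P$. With Lemma~\ref{lem:decay} we obtain
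\[
\ex|\Phi_0-\Phi_{4\ell}|\le C\ell\sum_u|u|\,\ex|\Psi(u,0)|^2+C\ell^{-8}\le C\ell\,rN(\eta)+C\ell^{-8}.
\]
The variables $\Phi_0$ and $\Phi_{4\ell}$ are independent and have the same mean. Jensen's inequality, \eqref{eq:seq} and \eqref{eq:mean} therefore give
\begin{equation}\label{eq:det}
\ex|\Phi_0-m\,w_\eta|\longrightarrow0 .
\end{equation}

\smallskip
{\it The flux is almost an integer.} Here we use an approximate form of the integrality of the index. We write $\|\cdot\|_1$ for the trace norm.

\begin{lem}\label{lem:integer}
Let $\hat T$ be a bounded operator of range $r$ on a cylinder, let $Z=\{-3r\le x_1<3r\}$, and set
\[
\epsilon:=\|\chi_Z(\hat T^*\hat T-1)\chi_Z\|_1+\|\chi_Z(\hat T\hat T^*-1)\chi_Z\|_1 .
\]
Then the flux \eqref{eq:flux} satisfies $\dist(\Phi_0,\ze)\le7\epsilon$.
\end{lem}

The proof is given in Appendix~\ref{app:integer}.

Divide $Z$ into three rectangles $P$ along the arcs, and let $P^+$ be the $2r$-neighbourhood of $P$ in $Z$. Then $\|\chi_Z(\hat T^*\hat T-1)\chi_Z\|_1\le\sum_P\|\chi_P(\hat T^*\hat T-1)\chi_{P^+}\|_1$. We pass to the plane again. By \eqref{eq:quad} and \eqref{eq:TPsi}, the mean of each term is at most
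\[
\ex\|\chi_P\Psi^*\Psi\chi_{P^+}\|_1+C\ell^{-6}\le\ex\Tr\chi_{P^+}\Psi^*\Psi+C\ell^{-6}\le C\ell\,rN(\eta)+C\ell^{-6}.
\]
The same estimate holds for $\hat T\hat T^*$. Thus $\ex\,\epsilon\to0$ by \eqref{eq:seq}.

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Lemma~\ref{lem:integer} and \eqref{eq:det} show that $\dist(m\,w_\eta,\ze)\to0$, both for $m=10\ell$ and for $m=10\ell+1$. Taking the difference gives $\dist(w_\eta,\ze)\to0$. This contradicts Proposition~\ref{prop:winding}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:decay}}
\label{app:decay}

The three operators are functions $\varphi(H)$, or blocks of such functions, with
\[
\varphi(E)=\frac s{E-is},\qquad\frac E{\sqrt{E^2+\eta^2}},\qquad\frac{\eta\,{\rm sgn}(E)}{\sqrt{E^2+\eta^2}} .
\]
All of them are bounded by $1$ on $\re$. Let $K>E_0$ be a deterministic bound on $\|H\|$, and put $J=[-K,-E_0]\cup[E_0,K]$. The functions extend holomorphically to the neighbourhood $\{E_0/2<|{\rm Re}\,z|<K+1,\ |{\rm Im}\,z|<1\}$ of $J$, with a bound independent of $s$ and $\eta$.

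By the Bernstein--Walsh theorem \cite[Sec.~6.3]{Ransford}, there are polynomials $q_n$ of degree at most $n$ with $|\varphi-q_n|\le Ce^{-cn}$ on $J$. The constants depend only on $J$, the neighbourhood and the bound. Being bounded on $[E_0,K]$, these polynomials satisfy $|q_n|\le Ce^{Cn}$ on $I$. Now
\[
\varphi(H)=q_n(H)+\bigl((\varphi-q_n)\chi_I\bigr)(H)+\bigl((\varphi-q_n)\chi_J\bigr)(H).
\]
For $|x-y|>Rn$ the first term does not contribute to $\varphi(H)(x,y)$. Hence \eqref{eq:DL} gives
\[
\ex|\varphi(H)(x,y)|\le Ce^{Cn}e^{-\kappa_0|x-y|}+Ce^{-cn}.
\]
Choose $n$ to be the integer part of a sufficiently small multiple of $|x-y|$. \qed

\section{Proof of Lemma~\ref{lem:integer}}
\label{app:integer}

We may assume $\epsilon\le1$. Let $\chi_0$ and $\chi_+$ be the projections onto $\{-r\le x_1<r\}$ and $\{x_1\ge r\}$. Put
\[
D=\hat T^*\hat T-1,\qquad D'=\hat T\hat T^*-1,\qquad Y=\Lambda\hat T\chi_0,\qquad Q=Y^*Y .
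\]
The finite-rank operator $Q$ plays the role of the projection $U^*\Lambda U$ near the cut. Summing over the columns of $Y$ gives
\begin{equation}\label{eq:trQ}
\Tr Q=\Phi_0+\Tr\Lambda\chi_0+\Tr\Lambda\chi_0D .
\end{equation}
The second term is an integer, and the third is bounded by $\epsilon$.

Since $\hat T$ has range $r$, the range of $\hat T^*Y$ is supported in $\{x_1\ge-r\}$, and $\chi_+\hat T^*\Lambda=\chi_+\hat T^*$. Therefore $\chi_+\hat T^*Y=\chi_+D\chi_0$, and
\[
Q^2=Y^*\hat T\chi_0\hat T^*Y=Y^*\hat T(1-\chi_+)\hat T^*Y
=Q+Y^*D'Y-(\chi_+D\chi_0)^*(\chi_+D\chi_0).
\]
Only sites in $Z$ enter the last two terms, and $\|Y\|^2\le1+\epsilon$. Thus $\|Q^2-Q\|_1\le(1+\epsilon)\epsilon+\epsilon^2\le3\epsilon$. Every real number $q$ satisfies $\dist(q,\{0,1\})\le2|q^2-q|$. Summing over the eigenvalues of $Q$ gives $\dist(\Tr Q,\ze)\le6\epsilon$, and the lemma follows from \eqref{eq:trQ}. \qed

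\end{document}
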